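# Mean curvature flow of clusters with quadruple points and higher junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short-time existence, uniqueness and regularity for multiphase mean curvature flow starting from any $C^1$ cluster whose junctions are modelled on simplices and satisfy Herring's angle condition. The result holds in every dimension, with general surface tensions and mobilities. In $\mathbb R^3$ it covers clusters with quadruple points, for which short-time existence of regular solutions was open.

## 1. Introduction

In the standard model of grain growth, the interfaces between phases move by mean curvature and meet in threes at prescribed angles. In $\mathbb R^3$ the triple lines typically end at *quadruple points*, where four lines and six sheets meet. Existence and uniqueness for networks of surfaces was the stated motivation of Freire's paper [F1].

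### Previous results

- For planar networks, existence and uniqueness are due to Bronsard–Reitich [BR], Mantegazza–Novaga–Tortorelli [MNT] and Gößwein–Menzel–Pluda [GMP]. Ilmanen–Neves–Schulze [INS] proved existence from non-regular networks.
- In higher dimensions, Freire [F1, F2] treated triple junctions of graphs. Depner–Garcke–Kohsaka [DGK] removed the graph assumption. Schulze–White [SW] proved short-time existence for clusters with triple edges in any codimension. All these existence theorems exclude higher junctions.
- Weak solutions exist from very general data (Brakke [B], Kim–Tonegawa [KT]), but these theories give neither uniqueness nor regularity at quadruple points. Liao [Li] considers self-similar solutions coming out of cones.
- In the static case, $C^{1,\alpha}$ regularity at quadruple points is due to Taylor [T] and Colombo–Edelen–Spolaor [CES].

Hensel and Laux [HL, §1] write of clusters with quadruple points: "For these systems, even the short-time existence of regular solutions has not been established." We solve this problem and its analogue in all dimensions.

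### Statement

Let $M$ be a flat $d$-torus or $\mathbb R^d$, with $d\ge2$. Fix phases $1,\dots,N$, tensions $\sigma_{ij}=\sigma_{ji}>0$ and speeds $\kappa_{ij}=\kappa_{ji}>0$.

A set $I$ of $k+1$ phases is *admissible* if there are affinely independent points $q_i\in\mathbb R^d$, $i\in I$, with $|q_i-q_j|=\sigma_{ij}$. The associated *model partition* gives phase $i$ the region where $q_i\cdot x$ is largest (compare [LM]). Its interfaces form a *model cone*. Their unit normals $\nu_{ij}=(q_j-q_i)/\sigma_{ij}$ satisfy Herring's condition
$$\sigma_{ij}\nu_{ij}+\sigma_{jl}\nu_{jl}+\sigma_{li}\nu_{li}=0 .$$
For $d=3$ and equal tensions, the model cones are the plane, the $120^\circ$ triple junction and the tetrahedral cone. These are the three cones in Plateau's laws.

A **regular cluster** is a compact set $\Gamma\subset M$ with a partition of its complement into open sets $\Omega_1,\dots,\Omega_N$, subject to the following condition. Near each $p\in\Gamma$ there is a $C^1$ diffeomorphism $\psi$, with $\psi(p)=0$ and $D\psi(p)=\mathrm{Id}$, that carries the partition to a model partition.

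For $U\in C^1(M;\mathbb R^N)$, let $I(x)$ be the set of indices maximizing $U_i(x)$. We call $U$ a **potential** if the vectors $\nabla U_i(x)$, $i\in I(x)$, are affinely independent for every $x$. A potential defines a cluster with phases $\Omega_i=\{x:I(x)=\{i\}\}$, closed *sheets* $\Gamma_{ij}=\{x:I(x)\supset\{i,j\}\}$ and *strata* $\{x:I(x)=I\}$. Every regular cluster has a potential (§2).

We write $C^{m}$, for $m$ not an integer, for the parabolic Hölder space $C^{m,m/2}$. A **regular flow** on $[0,T]$ is a family of regular clusters $\Gamma_t$ with potentials $U(\cdot,t)$ such that:

- $U$ and $DU$ are continuous on $M\times[0,T]$;
- for some $\gamma>0$, $U$ is locally $C^{1+\gamma}$ on $M\times(0,T]$;
- for $t>0$ the open sheets move smoothly, with normal velocity $\kappa_{ij}\vec H$.

If $M=\mathbb R^d$, we also require the $\Gamma_t$ to lie in a compact set.

**Theorem 1.1.** There is $\alpha_*\in(0,1]$, depending only on $d$ and $\sigma$, such that the following holds for every regular cluster $\Gamma_0$.

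1. **Existence and uniqueness.** There is a regular flow starting at $\Gamma_0$ on a maximal interval $[0,T_{\max})$, with $T_{\max}>0$. Every regular flow starting at $\Gamma_0$ is a restriction of it.

2. **Stability.** There are $T,\delta_0>0$ such that every regular cluster $F(\Gamma_0)$ with $\|F-\mathrm{id}\|_{C^1}<\delta_0$ flows for time at least $T$. The flow depends continuously on $F$ in $C^1$. If $F(\Gamma_0)$ violates Herring's condition, there is still a flow that is regular on compact subintervals of $(0,T]$ and converges uniformly to $F(\Gamma_0)$ as $t\to0$.

3. **Continuation.** If $T_{\max}<\infty$, no sequence $\Gamma_{t_m}$ with $t_m\uparrow T_{\max}$ converges in $C^1$ to a regular cluster.

4. **Regularity.** Let $t>0$ and $0<\beta<\alpha_*$. The potentials can be taken in $C^{1+\beta}$ near time $t$. The space-time track of every stratum is real-analytic, and the sheets are smooth up to the open triple junctions. There is a vector field $V\in C^{1,\beta}(M)$ whose normal part on each sheet of $\Gamma_t$ is $\kappa_{ij}\vec H$.

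5. **Energy identity.** For $t>0$ and $\varphi\in C^1(M)$,
$$\frac d{dt}\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}(t)}\varphi=\sum_{i<j}\sigma_{ij}\kappa_{ij}\int_{\Gamma_{ij}(t)}\big(\nabla\varphi\cdot\vec H-\varphi|\vec H|^2\big).$$

For $d=3$ and equal tensions, one can take $\alpha_*=\pi/\arccos(-1/3)-1\approx0.644$.

Convergence of clusters here means convergence of ambient diffeomorphisms that parametrize them. When $\sigma=\kappa=1$, part 5 says that the flow is a Brakke flow with equality. We do not claim uniqueness among weak solutions.

### Method

Two obstacles arise at a quadruple point.

First, the $C^{2+\alpha}$ estimates used for triple junctions are false there. The linearized problem on the tetrahedral cone has a solution that is homogeneous of degree $1+\alpha_*<2$. We prove a $C^{1+\beta}$ estimate instead, using a spectral gap that holds on every model cone (§3).

Second, the angle conditions on different triple lines are not independent where the lines meet: only five of the eight are. We rewrite Herring's condition as the continuity of a single scalar function on the cluster (§2). In this form the linearized problem needs no compatibility conditions.

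The blow-up argument follows Simon [Si] and Serra [Se]. The spectral gap adapts the Lichnerowicz–Reilly argument; Jacobi fields on equiangular two-dimensional cones were studied in [CES]. The scale-invariant norms are in the spirit of Koch–Lamm [KL], and analyticity uses Angenent's parameter trick [A]. We use without proof the interior and Dirichlet parabolic Schauder estimates and Campanato's characterization of Hölder spaces [L], the Galerkin method, the Aubin–Lions lemma and the analytic implicit function theorem.

A compact subset of $\mathbb R^d$ can be placed in a large torus, so from now on $M$ is a torus. Constants $c,C$ depend only on $d,N,\sigma,\kappa,\beta$.

## 2. Potentials

We often use the following *triangle rule*. If three vectors span a plane and sum to zero, then any vanishing linear combination of them has equal coefficients. Any two edges of a simplex are joined by a chain of triangles. Hence two nondegenerate simplices with parallel corresponding edges are homothetic.

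Let $U$ be a potential, let $p\in M$, and put $I=I(p)$. Given affinely independent $(q_i)_{i\in I}$, let $Q=\operatorname{span}\{q_j-q_i\}$. Define $\psi$ near $p$ by
$$(q_j-q_i)\cdot\psi=U_j-U_i\quad(i,j\in I),\qquad \psi(x)-(x-p)\in Q. \tag{2.1}$$
For $q_i=\nabla U_i(p)$ we have $D\psi(p)=\mathrm{Id}$, and $\psi$ carries the cluster to the partition defined by the $q_i$. The triangle rule now gives two facts.

**(P1)** The cluster of $U$ is regular if and only if, at each $x$, the numbers $|\nabla U_j-\nabla U_i|/\sigma_{ij}$ are equal for all distinct $i,j\in I(x)$.

**(P2)** Local potentials of one cluster can be glued by a partition of unity to a potential of that cluster. Indeed, gluing preserves $I(x)$, and at $x$ it averages positively homothetic simplices.

**Lemma 2.1.** Let $U$ be a potential with cluster $\Gamma$. If $\tilde U$ is close to $U$ in $C^1$, then $\tilde U$ is a potential with cluster $F(\Gamma)$, where $F\to\mathrm{id}$ in $C^1$ as $\tilde U\to U$.

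*Proof.* Cover $\Gamma$ by finitely many small balls $B_m$ on which the charts (2.1) are embeddings. Choose $\chi_m\ge0$ supported in $B_m$, with sum at most $1$ and equal to $1$ near $\Gamma$. Put
$$U^m=U+(\chi_1+\dots+\chi_m)(\tilde U-U).$$
The last $U^m$ has the same cluster as $\tilde U$.

On $B_m$, form the charts of $U^{m-1}$ and $U^m$ with the same $q$. They are $C^1$-close embeddings that agree outside $\operatorname{supp}\chi_m$. Their transition map extends by the identity to a diffeomorphism carrying one cluster to the next. Compose these diffeomorphisms. ∎

An **$\varepsilon$-reference** is the cluster $\Gamma^*$ of a smooth potential $U^*$ such that every $I(x)$ is admissible and
$$n_{ij}:=\nabla(U_j^*-U_i^*)/\sigma_{ij}\quad\text{satisfies}\quad \big||n_{ij}|-1\big|\le\varepsilon\ \text{ on }\Gamma^*_{ij}.$$

**Lemma 2.2.** Every regular cluster $\Gamma_0$ has a potential. For each $\varepsilon>0$ it can be written as $(\mathrm{id}+W_0)(\Gamma^*)$, where $\Gamma^*$ is an $\varepsilon$-reference, $W_0\in C^1$ and $|DW_0|<\varepsilon$.

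*Proof.* Cover $\Gamma_0$ by small charts as in the definition of a regular cluster, with $|D\psi-\mathrm{Id}|\le\varepsilon/2$. In a chart, take $U_i=q_i\cdot\psi$ for $i\in I$ and $U_i=-1$ otherwise. In $\Omega_i$, take $U$ to be the $i$th unit vector. Gluing by (P2) gives a potential with $||n_{ij}|-1|\le\varepsilon/2$ on the sheets. Mollify it and apply Lemma 2.1. ∎

Suppose $\varepsilon$ is small. At each $p\in\Gamma^*$ we can place a model simplex $q$ whose edges are within $C\varepsilon$ of those of $(\nabla U^*_i(p))$. Near $p$, the chart (2.1) is then smooth, maps $\Gamma^*$ to a model cone, and satisfies
$$|D\psi-\mathrm{Id}|\le C\varepsilon,\qquad n_{ij}=D\psi^T\nu_{ij},\qquad D\psi^{-1}Q=Q. \tag{2.2}$$
We call these *reference charts*.

## 3. The linear problem on a model cone

### 3.1 Formulation

On any cluster, a *family* assigns a function to each closed sheet. A **section** is a family $u$ with $u_{ji}=-u_{ij}$ and
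$$\sigma_{ij}u_{ij}+\sigma_{jl}u_{jl}+\sigma_{li}u_{li}=0$$
on every triple junction. A family $g$ with $g_{ji}=g_{ij}$ is **matched** if, at each point, all sheets through that point carry the same value.

Let $Z$ be the set where at least three phases meet, and let $\delta=\operatorname{dist}(\cdot,Z)$. An unmarked integral means $\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}$.

Let $\mathcal C$ be a model cone with $k+1$ phases. It is invariant under translations along its *spine* $Q^\perp$. On a triple face $\Sigma$, let $\eta_e$ be the outward conormal of the sheet $e\in\{ij,jl,li\}$. Then $\eta_e=J\nu_e$, with the same right-angle rotation $J$ of the plane $\Sigma^\perp$ for all three sheets.

Given $g$, let $S_g$ be the unique symmetric form on $\Sigma^\perp$ with $S_g(\nu_e,\nu_e)=g_e$ for these three sheets. We study sections $u$ solving
$$\begin{cases}\partial_tu-\kappa\Delta u=f&\text{on each sheet},\\ \partial_{\eta_e}u_e-S_g(\nu_e,\eta_e)\ \text{ is independent of }e\in\{ij,jl,li\}&\text{on each triple face.}\end{cases}\tag{3.1}$$
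Adding a matched family to $g$ does not change the problem.

**Lemma 3.1.**

(a) For a $C^1$ vector field $X$, the section $u=\nu\cdot X$ satisfies the second line of (3.1) if and only if $\nu\cdot DX\,\nu-g$ is matched.

(b) If $g$ is constant on each sheet and $f=0$, then (3.1) has a time-independent solution that is linear on each sheet, with slope at most $C|g|$.

*Proof.* (a) On $\Sigma^\perp$, write $DX-S_g=a\,\mathrm{Id}+a'J+S$ with $S$ symmetric and trace-free. The first condition says that the three numbers $\nu_e\cdot SJ\nu_e$ are equal. The second says that the three numbers $\nu_e\cdot S\nu_e$ are equal. Both $S$ and $SJ$ are symmetric and trace-free, so each condition is equivalent to $S=0$. Matching on all closed triple faces implies matching everywhere.

(b) A quadratic form on $Q$ can be prescribed freely on the edges of a simplex. Take $S$ with $S(\nu_{ij},\nu_{ij})=g_{ij}$, and apply (a) to $X=Sx$. ∎

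A *weak solution* of (3.1) is a section $u$, locally in $L^2_tH^1_x$, such that
$$\frac d{dt}\int\kappa^{-1}u\varphi+\int\nabla u\cdot\nabla\varphi=\int\kappa^{-1}f\varphi+\sum_\Sigma\int_\Sigma\sum_e\sigma_eS_g(\nu_e,\eta_e)\varphi_e \tag{3.2}$$
for all compactly supported $H^1$ sections $\varphi$.

The sheet $\mathcal C_{ij}$ is the product of the spine and an orthant with coordinates $y_l=(q_i-q_l)\cdot x\ge0$, $l\ne i,j$. At any point of another sheet, some $y_l\le0$. It follows that $\delta$ is comparable to $\min_l y_l$ on $\mathcal C_{ij}$. It also follows that every ball $B_{c\delta(x)}(x)$ meets at most one sheet.

Integrating along coordinate rays gives, for $0<\beta<1$ and $r>0$,
$$\int_{\partial\mathcal C_{ij}}|\varphi|\le C\int|\nabla\varphi|,\qquad \int\min(\delta,r)^{\beta-1}|\varphi|\le Cr^\beta\int\big(|\nabla\varphi|+r^{-1}|\varphi|\big).\tag{3.3}$$

For $k\ge3$, let $\Lambda$ be the intersection of $\mathcal C$ with the unit sphere of $Q$. The form $\int|\nabla\phi|^2$ on $H^1$ sections of $\Lambda$ has discrete spectrum. Write its eigenvalues as $\gamma(\gamma+k-3)$ with $\gamma\ge0$, and call these $\gamma$ the *exponents*.

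Let $\gamma_+$ be the least exponent greater than $1$, and put $\alpha(\mathcal C)=\min(1,\gamma_+-1)$. For $k\le2$ put $\alpha(\mathcal C)=1$. There are finitely many model cones up to isometry, so
$$\alpha_*:=\min_{\mathcal C}\alpha(\mathcal C)>0 .$$
From now on $0<\beta<\alpha_*$.

### 3.2 The estimate at the junctions

For $z=(x,t)$ let $P_r(z)=B_r(x)\times(t-r^2,t]$. Let $|h|_{m;z,r}$ be the $C^m$ norm of $h$ on $P_r(z)$, computed after rescaling the cylinder to unit size. For a family we take the maximum over the sheets. Put
$$A(u;z,r)=\Big(r^{-d-1}\iint_{P_r(z)}u^2\Big)^{1/2}.$$

**Proposition 3.2.** Let $u$ be a weak solution in $P_R(z)$, with $z$ arbitrary. Suppose $|f|\le D\min(\delta,R)^{\beta-1}$ and $|g|_{\beta;z,R}\le DR^\beta$. Then
$$|u|_{1+\beta;z,R/2}\le C\big(A(u;z,R)+DR^{1+\beta}\big).$$

*Proof.* We use induction on $k$. Suppose $x$ has distance $s>0$ from the spine. A phase minimizing $q_i\cdot x$ is absent from $B_{2cs}(x)$. In that ball $\mathcal C$ is therefore a model cone with fewer phases, and the induction hypothesis applies. For $k=1$ every point of $\mathcal C$ lies on the spine.

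**Step 1. For $k\ge3$, no exponent lies in $(0,1)$. Eigenfunctions with exponent $0$ are constant on each sheet, and those with exponent $1$ are linear on each sheet.**

The claim for exponent $0$ is clear.

*The case $k=3$.* Here $\Lambda$ has four vertices and six great-circle arcs, each shorter than $\pi$. An eigenfunction satisfies $\phi''=-\gamma^2\phi$, which proves the claim for $\gamma=1$.

Suppose $0<\gamma<1$. Orient the sphere, and differentiate $\phi_{ij}$ in the direction obtained by turning $\nu_{ij}$ through a right angle. The derivative $w$ does not depend on the order of $i,j$. The junction conditions for $\phi$ say that $w$ is continuous and that
$$\sum_e\sigma_e\partial_{\eta_e}w=0\quad\text{at each vertex}.\tag{3.4}$$

For $a\in\mathbb R^4$ and $0\le\gamma\le1$, let $\mathcal E_\gamma(a)$ be the minimum of $\int(v'^2-\gamma^2v^2)$ over continuous $v$ with vertex values $a$. The minimizer exists and is unique, because the arcs are shorter than $\pi$. It satisfies (3.4) exactly when $a$ lies in the kernel of the quadratic form $\mathcal E_\gamma$. For $a\ne0$, the value $\mathcal E_\gamma(a)$ strictly decreases in $\gamma$.

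Linear functions on $Q$ satisfy (3.4), since $\sum\sigma_e\eta_e=0$. So $\mathcal E_1$ vanishes on a three-dimensional subspace. Also $\mathcal E_0(1,1,1,1)=0$. For $0<\gamma<1$, the form $\mathcal E_\gamma$ is therefore positive definite on a three-dimensional subspace and negative on $(1,1,1,1)$. It is thus nondegenerate. Hence $w=0$, and so $\phi=0$.

*The case $k\ge4$.* The sheets of $\Lambda$ are spherical simplices of dimension $m=k-2\ge2$, with totally geodesic faces. Let $\phi$ have eigenvalue $\lambda>0$ and exponent $\gamma$. Away from the spine, $r^\gamma\phi$ is a stationary solution of (3.1) with zero data. By induction, $\phi$ is $C^{1,\beta}$ on each closed sheet.

Near a triple face, identify the three sheets of $\mathcal C$ with one half-space. For a stationary solution $u$, the sum $\sum\sigma_eu_e$ extends harmonically by odd reflection. The differences $u_e-u_{e'}$ extend harmonically by even reflection. So $\phi$ is smooth up to the open faces. Interior estimates for harmonic functions give
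$$|\nabla^2\phi|=O\big(\operatorname{dist}(\cdot,Z_4)^{\beta-1}\big),$$
where $Z_4$ is the set where at least four phases meet.

The field $Y=\nabla^2\phi\,\nabla\phi-\Delta\phi\,\nabla\phi$ satisfies
$$\operatorname{div}Y=|\nabla^2\phi|^2-(\Delta\phi)^2+(m-1)|\nabla\phi|^2 .$$
On a face $\Sigma$,
$$Y\cdot\eta=\nabla^\Sigma\phi\cdot\nabla^\Sigma\partial_\eta\phi-\partial_\eta\phi\,\Delta^\Sigma\phi .$$
Here $\partial_\eta\phi$ is the same on the three sheets, and $\sum\sigma_e\phi_e=0$. So the weighted sum of the three fluxes vanishes.

Cut off $Y$ by an ambient function at distance $s$ from $Z_4$. This set has codimension two in the sheets, so the error is $O(s^{-1}s^2s^{\beta-1})=O(s^\beta)$. Letting $s\to0$ gives
$$\int|\nabla^2\phi|^2=\lambda(\lambda-m+1)\int\phi^2 .$$
Since $|\nabla^2\phi|^2\ge\lambda^2\phi^2/m$, we get $\lambda\ge m$, that is, $\gamma\ge1$. Equality forces $\nabla^2\phi=-\phi\,\mathrm{Id}$, so $\phi$ is linear on each sheet.

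**Step 2. A Liouville theorem.**

Let $\mathcal A$ be the space of time-independent solutions with $f=g=0$ that are affine on each sheet. We claim that a weak solution $u$ on $\mathcal C\times(-\infty,0]$ belongs to $\mathcal A$ if $f=g=0$ and $A(u;0,R)=O(R^{1+\beta})$ as $R\to\infty$.

First suppose $u$ is independent of $t$ and of the spine variable $y$. For $k\le2$ it is affine on each sheet. For $k\ge3$, separation of variables gives $u=\sum c_jr^{\gamma_j}\phi_j$; the other radial solutions have infinite energy at the origin. By orthogonality, a bound $A(u;0,R)=O(R^\mu)$ leaves only the terms with $\gamma_j\le\mu$. By Step 1, such a solution is zero if $\mu<0$, constant on each sheet if $\mu<1$, and affine on each sheet if $\mu=1+\beta$.

In general, mollify in $(y,t)$ and test (3.2) with $\zeta^2u$ and $\zeta^2\partial_tu$, where $\zeta$ is a cutoff. This gives
$$R\,A(\nabla u;0,R)+R^2A(\partial_tu;0,R)\le CA(u;0,2R).$$
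By iteration, $\partial_y^a\partial_t^ju$ is a weak solution with growth exponent $1+\beta-|a|-2j$. It vanishes once this exponent is below $-(d+1)/2$. So $u$ is a polynomial in $(y,t)$.

Suppose a derivative with $|a|+2j\ge2$ is nonzero, and choose one with $|a|+2j$ maximal. It is independent of $(y,t)$ and has negative growth exponent, which is impossible. Hence $u=u_0+\sum y_lu_l$, with $u_0,u_l$ independent of $(y,t)$. Each $u_l$ has growth exponent $\beta$, so it is constant on each sheet. Then $y_lu_l\in\mathcal A$, and $u_0\in\mathcal A$ by the first case.

**Step 3. Decay at a point of the spine.**

Let $z=0$ and $R=1$. By Lemma 3.1(b) we may subtract a linear solution and assume $g(0)=0$. Put $\Theta(r)=\min_{a\in\mathcal A}A(u-a;0,r)$. We claim that
$$\Theta(r)\le Cr^{1+\beta}\big(A(u;0,1)+D\big),\qquad 0<r\le1.\tag{3.5}$$

If not, there are solutions $u_m$ with $A(u_m;0,1)+D_m\le1$, and numbers $s_m>0$, such that
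$$K_m:=\max_{s_m\le r\le1}r^{-1-\beta}\Theta_m(r)\to\infty .$$
The maximum is attained at some $r_m\to0$. Let $a_m\in\mathcal A$ be the best approximation at radius $r_m$, and put
$$v_m(x,t)=\frac{(u_m-a_m)(r_mx,r_m^2t)}{K_mr_m^{1+\beta}}.$$
Then $A(v_m;0,1)=1$, and $v_m$ is orthogonal to $\mathcal A$ in $L^2(P_1)$.

For $1\le R\le1/r_m$, the distance from $v_m$ to $\mathcal A$ at radius $R$ is at most $R^{1+\beta}$. The best approximations at radii $2^j$ and $2^{j+1}$ therefore differ by at most $C2^{j\beta}R$ on $P_R$, when $2^{j+1}\le R$. Summing over $j$ gives $A(v_m;0,R)\le CR^{1+\beta}$.

On $P_R$ the data of $v_m$ satisfy $|f|\le K_m^{-1}\min(\delta,R)^{\beta-1}$ and $|g|\le CK_m^{-1}R^\beta$. By (3.3), the right side of (3.2) tends to zero locally in the dual of $H^1$. Testing with $\zeta^2v_m$ bounds $v_m$ locally in $L^2_tH^1_x$.

By Aubin–Lions on each sheet, a subsequence converges in every $L^2(P_R)$ to a solution $v$ as in Step 2. Thus $v\in\mathcal A$. But $v$ is orthogonal to $\mathcal A$ and has norm one. This proves (3.5).

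**Step 4. Conclusion.**

Scale to $R=1$ and put $K=A(u;z,1)+D$. Let $z_1=(x,t)\in P_{3/4}(z)$ with $x\in\mathcal C$. Let $x'$ be the nearest point of the spine, and let $s=|x-x'|$. We show that, for all small $r$, some family $a$ that is affine on each sheet satisfies
$$A(u-a;z_1,r)\le CKr^{1+\beta}.\tag{3.6}$$

If $s\ge1/16$, this follows from the induction hypothesis. Otherwise, Step 3 at $(x',t)$ gives (3.6) for $r\ge cs/2$.

For $r<cs/2$, let $a$ be the approximation at $(x',t)$ at radius $2s$, including the linear solution subtracted in Step 3. Then $u-a$ has boundary datum $g-g(x',t)$, whose norm $|\cdot|_{\beta;z_1,cs}$ is at most $CDs^\beta$. The induction hypothesis for $u-a$ in $P_{cs}(z_1)$ gives (3.6).

The sheets are convex cones, so Campanato's theorem turns (3.6) into the stated estimate. ∎

### 3.3 The tetrahedral exponent

For $k=3$ and equal tensions, all arcs have length $\ell=\arccos(-1/3)$. Let $w=\phi'$ as in Step 1. If $\sin\gamma\ell\ne0$, condition (3.4) reads
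$$\sum_{b\ne a}w_b=3\cos(\gamma\ell)\,w_a$$
for the vertex values. This forces $\cos\gamma\ell=-1/3$. So no exponent lies in $(1,\pi/\ell)$.

The value $\pi/\ell$ does occur. Take $w=c_e\sin(\pi s/\ell)$, where $c_e$ equals $1$, $-1$ and $0$ on the three pairs of opposite arcs, and take $\phi=w'$. This gives the value of $\alpha_*$ in Theorem 1.1. It also shows that Proposition 3.2 fails on this cone for $\beta>\alpha_*$.

## 4. Linear theory in weighted spaces

We work on a model cone or a reference, for $0<t\le T$. Put $\rho=\min(\delta(x),\sqrt t)$. For ambient functions, or for families on the sheets, define
$$\|g\|_0=\sup_z|g|_{\beta;z,\sqrt t/2},\qquad \|h\|_1=\sup_zt^{-1/2}|h|_{1+\beta;z,\sqrt t/2},$$
$$\|f\|_*=\sup_{z:\,x\notin Z}t^{\beta/2}\rho^{1-\beta}|f|_{\beta;z,\rho/2},\qquad \|h\|_2=\|h\|_1+\|D^2h\|_*+\|\partial_th\|_* .$$
Directly from the definitions,
$$\begin{gathered}\|gg'\|_0\le C\|g\|_0\|g'\|_0,\qquad \|gf\|_*\le C\|g\|_0\|f\|_*,\qquad \|Dh\|_0\le C\|h\|_1,\\ \|h\|_0\le C\sqrt T\|h\|_1,\qquad \|g\|_*\le C\sqrt T\|g\|_0 .\end{gathered}\tag{4.1}$$

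We write $o(1)$ for a quantity that tends to zero as $T\to0$ with the reference fixed. Derivatives of fixed smooth coefficients and cutoffs, and the curvature of $\Gamma^*$, contribute only $o(1)$ terms. Thus reference charts change the norms by at most a factor $C$ when $T$ is small.

If $\chi_a\ge0$ are fixed smooth functions with $\sum\chi_a\le1$, then in each of the four norms
$$\Big\|\sum\chi_ah_a\Big\|\le(C+o(1))\max_a\|h_a\|.\tag{4.2}$$
For this reason our constants do not depend on the reference or on the number of charts.

### 4.1 Solvability on a cone

**Proposition 4.1.** On a model cone, let $f$ and $g$ have bounded spatial support and finite norms $\|f\|_*$, $\|g\|_0$. Then (3.1) has a unique solution with $\|u\|_2<\infty$, and
$$\|u\|_2\le C(\|f\|_*+\|g\|_0).$$

*Proof.* Normalize so that $\|f\|_*+\|g\|_0=1$. Then $|g|\le1$ and $|f|\le t^{-\beta/2}\delta^{\beta-1}+t^{-1/2}$. By (3.3), the right side of (3.2) lies in $L^2_t(H^1_x)'+L^1_tL^2_x$. The Galerkin method gives a weak solution with $u(0)=0$.

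Fix $x_0$ and $R\le\sqrt T$. Let $\zeta=e^{-|x-x_0|/R}$ and $e(t)=\int\kappa^{-1}\zeta^2u^2$. Test with $\zeta^2u$, and use (3.3) and $\int\zeta^2\le CR^{d-1}$. For $t\le R^2$ this gives
$$e'\le\frac{C}{R\sqrt t}\,e+CR^{d-1}\Big[(R^2/t)^\beta+R/\sqrt t\Big].$$
Gronwall's inequality yields $e\le CR^{d+1}$. Hence $A(u;z,\sqrt t/2)\le C\sqrt t$ for every $z$. Proposition 3.2, with $D=Ct^{-\beta/2}$, and a covering argument give $\|u\|_1\le C$.

On $P_{c\rho}(z)$, the function $u$ differs from its affine Taylor polynomial by at most $Ct^{-\beta/2}\rho^{1+\beta}$. The interior Schauder estimate, applied to this difference, gives $\|u\|_2\le C$.

If $\|u\|_2<\infty$, then $\nabla u$ is continuous on the closed sheets and $\nabla^2u$ is locally integrable. Green's formula therefore shows that (3.1) and (3.2) are equivalent. Also $e(0+)=0$, so the energy inequality with zero data gives uniqueness. ∎

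### 4.2 Extending a section to a vector field

Let $\Gamma^*$ be an $\varepsilon$-reference. Cover it by finitely many reference charts $\psi_a$. Choose cutoffs $\chi_a\ge0$ with sum at most $1$ and equal to $1$ near $\Gamma^*$. Choose $0\le\tilde\chi_a\le1$, compactly supported in the $a$th chart and equal to $1$ near $\operatorname{supp}\chi_a$. On $\Gamma^*_{ij}$ put
$$b_{ij}=\sum_a\chi_aD\psi_a^{-1}\nu^a_{ij}.$$
By (2.2), $n\cdot b=1$ and $|b-n|\le C\varepsilon$.

**Lemma 4.2.** For small $T$ there is a linear map $E$ from sections on $\Gamma^*$ with $\|u\|_1<\infty$ to vector fields on $M$, with the following properties.

(a) $n\cdot Eu=u$ on every sheet.

(b) $\|Eu\|_j\le C\|u\|_j$ for $j=1,2$, and $\sup t^{-1/2}|Eu|\le C\sup t^{-1/2}|u|$.

(c) $E$ commutes with restriction to shorter time intervals.

(d) On each sheet, $Eu=\tilde X+vb$. Here $v$ is scalar, $\tilde X$ is smooth off $Z$, and $\|\tilde X\|_2\le C\|u\|_1$.

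(e) Given $p\in\Gamma^*$, the cover can be chosen so that near $p$ every $Eu$ takes values in the subspace $Q$ of the reference chart at $p$.

*Proof.* **Extension on a cone.** Number the phases $0,\dots,k$. We construct functions $w_0=0,w_1,\dots,w_k$ on $\mathbb R^d$ with $w_j-w_i=\sigma_{ij}u_{ij}$ on $\mathcal C_{ij}$.

Suppose $w_i$ is known for $i<j$. The closure of phase $j$ is the product of the spine and an orthant with coordinates $y_i=(q_j-q_i)\cdot x$. On its face $y_i=0$, for $i<j$, the required value of $w_j$ is $h=w_i+\sigma_{ij}u_{ij}$. These values agree where two faces meet, because $u$ is a section. Define
$$w_j=\sum_{\emptyset\ne S\subset\{0,\dots,j-1\}}(-1)^{|S|+1}\,h\circ\pi_S,$$
where $\pi_S$ sets $y_i=0$ for $i\in S$. This function has the required values on the faces. Extend it across each coordinate hyperplane in turn by the rule $w(-y)=3w(y)-2w(2y)$.

Define $X\in Q$ by $(q_j-q_0)\cdot X=w_j$. Then $\nu\cdot X=u$. The construction uses only linear substitutions at a fixed time, so it is bounded in the supremum norm and in $\|\cdot\|_1$.

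**Patching.** Apply this construction to $\tilde\chi_au$ in each chart. Pull back the resulting vector fields and sum them with weights $\chi_a$. By (2.2) and (4.2) we obtain a field $X^1$ with $n\cdot X^1=u$ and $\|X^1\|_1\le C\|u\|_1$.

**Smoothing away from $Z$.** Write $h=O_m(K)$ if
$$|h|_{m;z,c\rho}\le CKt^{-\beta/2}\rho^{1+\beta}\quad\text{whenever }x\notin Z.$$
If $h=O_{j+\beta}(K)$ with $j=1$ or $2$, then its extension by zero has $\|h\|_j\le CK$. Indeed, for two points at parabolic distance at least $c\rho$, the Hölder bounds follow from the pointwise bounds on $h$ and $Dh$.

Take a Whitney partition of unity $\theta_m$ on the complement of $Z$ in space-time, independent of $T$. It is subordinate to boxes
$$B_{c\rho_m}(x_m)\times(t_m,t_m+c^2\rho_m^2),\qquad \rho_m=\rho(x_m,t_m),$$
with bounded overlap. Each box meets at most one sheet.

Let $A_m$ be the best affine $L^2$ approximation of $X^1(\cdot,t_m)$ on the $m$th ball, and put $\tilde X=\sum\theta_mA_m$. On the $m$th box, $X^1-A_m=O_{1+\beta}(\|u\|_1)$. Comparing neighbouring $A_m$ shows that $\tilde X-A_m=O_{2+\beta}(\|u\|_1)$ there. Hence $X^1-\tilde X=O_{1+\beta}(\|u\|_1)$ and $\|\tilde X\|_2\le C\|u\|_1$.

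On each sheet let $v=u-n\cdot\tilde X=n\cdot(X^1-\tilde X)$. Then $v=O_{1+\beta}(\|u\|_1)$ and $v=O_{2+\beta}(\|u\|_2)$. Let $\pi_e$ be the nearest-point projection onto the sheet $e$. Let $\theta_e$ be the sum of those $\theta_m$ whose boxes meet $e$. Set
$$Eu=\tilde X+\sum_e\theta_e\,(v_eb_e)\circ\pi_e .$$

Properties (a), (b) and (d) follow. Property (c) holds because $A_m$ is computed at the bottom of its box. For (e), include the chart at $p$ and take its cutoff equal to $1$ near $p$. By (2.2), the fields $X^1$, $\tilde X$ and $b$ then take values in $Q$ near $p$. ∎

### 4.3 Solvability on a reference

Let $\mathcal U$ be the space of sections with $\|u\|_2<\infty$. Let $\mathcal F$ be the space of antisymmetric families with $\|f\|_*<\infty$. Let $\mathcal G$ be the space of symmetric families with $\|g\|_0<\infty$, modulo the closed subspace of matched families. Define $L:\mathcal U\to\mathcal F\times\mathcal G$ by
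$$Lu=\big(\partial_tu-\kappa\Delta u,\ [\,b\cdot\nabla(n\cdot X)\,]\big),$$
where $X$ is any vector field with $\|X\|_1<\infty$ and $n\cdot X=u$. The gradient here is the ambient one.

The class does not depend on $X$. Indeed, if $n\cdot X=0$ on the sheets, then $\nabla(n_{ij}\cdot X)=\lambda_{ij}n_{ij}$ on $\Gamma^*_{ij}$ for some family $\lambda$. The cyclic sum $\sum\sigma_en_e\cdot X$ vanishes identically on $M$, so $\sum\sigma_e\lambda_en_e=0$ on triple junctions. By the triangle rule, $\lambda=b\cdot\nabla(n\cdot X)$ is matched.

**Proposition 4.3.** There is $\varepsilon_0>0$ such that, for every $\varepsilon$-reference with $\varepsilon\le\varepsilon_0$ and all sufficiently small $T$, the map $L$ is an isomorphism with $\|L^{-1}\|\le C$.

*Proof.* In the chart $\psi_a$, let $L_a$ be the operator of the model problem. By Lemma 3.1(a) and (2.2), its second component is $[(D\psi_a^{-1}\nu)\cdot\nabla(n\cdot X)]$.

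The leading coefficients of $L$ and $L_a$ differ by $O(\varepsilon)$. By (4.1), all lower-order terms and all commutators with cutoffs have operator norm $o(1)$. Multiplication by a cutoff preserves both sections and matched families.

Using Proposition 4.1, put
$$S(f,g)=\sum_a\chi_aL_a^{-1}(\tilde\chi_af,\tilde\chi_ag).$$
By (4.2), $\|S\|\le C$ and $\|LS-\mathrm{Id}\|\le C\varepsilon+o(1)$. So $L$ is onto.

Conversely, $u=\sum\chi_a\tilde\chi_au$, and Proposition 4.1 gives
$$\|u\|_2\le C\max_a\|L_a(\tilde\chi_au)\|\le C\|Lu\|+(C\varepsilon+o(1))\|u\|_2 .$$
Absorb the last term. ∎

## 5. Existence

Let $\Gamma^*$ be an $\varepsilon$-reference, and let $W_0\in C^1(M;\mathbb R^d)$ satisfy $|DW_0|<\varepsilon$. Let $W(\cdot,t)$ be the mollification of $W_0$ at scale $\sqrt t$. Then
$$|W-W_0|\le\varepsilon\sqrt t,\qquad \|DW\|_0+\|D^2W\|_*+\|\partial_tW\|_*\le C\varepsilon.\tag{5.1}$$

For small $u\in\mathcal U$, the maps
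$$\Phi_t=\mathrm{id}+W(\cdot,t)+Eu(\cdot,t)$$
are diffeomorphisms of $M$. The cluster $\Phi_t(\Gamma^*)$ has the potential $U^*\circ\Phi_t^{-1}$. The gradient differences of this potential are $\sigma_{ij}\omega_{ij}$, where $\omega=D\Phi^{-T}n$.

Let $G$ be the metric on the sheets pulled back by $\Phi_t$, and let $\nabla^2$ be the Hessian on $\Gamma^*$. For parameters $\tau$ near $1$ and $a\in\mathbb R^d$ with $|a|<1$, define
$$\mathcal N(u)=\Big(\omega\cdot\big(\partial_t\Phi-\tau\kappa\operatorname{tr}_G\nabla^2\Phi-a\big),\ [-\log|\omega|]\Big)\in\mathcal F\times\mathcal G .$$
The first component vanishes exactly when the sheets move with normal velocity $\tau\kappa\vec H+a^\perp$. By (P1), the second vanishes exactly when the clusters $\Phi_t(\Gamma^*)$ are regular. The parameters are needed only in §7; until then one may take $(\tau,a)=(1,0)$.

**Proposition 5.1.** There are $r,\varepsilon_1>0$ with the following property. Let $\varepsilon\le\varepsilon_1$ and $|\tau-1|<r$, and let $T$ be small in terms of the reference and its cover. Then $\mathcal N$ has exactly one zero with $\|u\|_2\le r$. This zero depends analytically on $(W_0,\tau,a)$. If $(\mathrm{id}+W_0)(\Gamma^*)$ is regular, then $\Phi_t\to\mathrm{id}+W_0$ in $C^1$ as $t\to0$.

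*Proof.* The quantities $\omega$, $G^{-1}$ and $\log|\omega|$ are analytic functions of $D\Phi$. By the product rules (4.1), $\mathcal N$ is analytic in $(u,W_0,\tau,a)$.

Let $\|u\|_2\le r$, and differentiate in a direction $h$, writing $X=Eh$. The first component of the derivative is
$$\omega\cdot(\partial_tX-\tau\kappa\operatorname{tr}_G\nabla^2X)$$
plus terms in which $DX$ multiplies $\partial_t\Phi$, $\nabla^2\Phi$ or $a$. These three factors have $\|\cdot\|_*$ norm at most $C(\varepsilon+r)+o(1)$. The second component is
$$\big[\,|\omega|^{-2}\,\omega\cdot DX\,D\Phi^{-1}\omega\,\big].$$

We have $\|D\Phi-\mathrm{Id}\|_0\le C(\varepsilon+r)$, $n\cdot X=h$ and $|b-n|\le C\varepsilon$. Together with (4.1) and (5.1), this gives
$$\|D\mathcal N(u)-L\|\le C(\varepsilon+r)+o(1),\qquad \|\mathcal N(0)\|\le C\varepsilon+o(1),$$
uniformly in $W_0,\tau,a$.

Choose $r$ small, then $\varepsilon\ll r$, then $T$ small. By Proposition 4.3, the map $u\mapsto u-L^{-1}\mathcal N(u)$ is a $\frac12$-contraction of the ball of radius $r$. Its fixed point satisfies
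$$\|u\|_2\le C\|\mathcal N(0)\|.\tag{5.2}$$
The implicit function theorem gives analytic dependence. By Lemma 4.2(c), estimate (5.2) also holds on every shorter time interval.

Suppose now that the initial cluster is regular. By (P1), the family $-\log|(\mathrm{Id}+DW_0)^{-T}n|$ is a continuous function on $\Gamma^*$. Extend it continuously to $M$ and mollify at scale $\sqrt t$. The result is a matched family $\tilde g$.

Since $DW_0$ is uniformly continuous, at $u=0$ we have
$$\|\log|\omega|+\tilde g\|_0+\|D^2W\|_*+\|\partial_tW\|_*\to0\quad\text{as }T\to0 .$$
Thus $\|\mathcal N(0)\|\to0$. By (5.2), $Eu(\cdot,t)\to0$ in $C^1$. ∎

By Lemma 2.2, this proposition applies to every regular cluster $\Gamma_0$. The potentials $U^*\circ\Phi_t^{-1}$ are continuous in $C^1$ down to $t=0$ and are $C^{1+\beta}$ for $t>0$. The open sheets are $C^{2+\beta}$ solutions of mean curvature flow, hence smooth. So $\Phi_t(\Gamma^*)$ is a regular flow starting at $\Gamma_0$.

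The time $T$ does not depend on $W_0$. Moreover $|\Phi_t-\Phi_0|\le C\sqrt t$, whether or not the initial cluster is regular. This proves existence and part 2 of Theorem 1.1.

## 6. Uniqueness

We must show that an arbitrary regular flow has a parametrization of the special form used in §5. We decrease $\varepsilon_1$ as needed, keeping $r$ fixed.

**Lemma 6.1.** Let $\Gamma'_t$ be a regular flow whose potential $U'$ is $C^{1+\beta}$ up to $t=0$. Suppose $\Gamma'_0=(\mathrm{id}+W_0)(\Gamma^*)$ as in §5. Then, for small $t$, the flow $\Gamma_t'$ is the one given by Proposition 5.1 with $(\tau,a)=(1,0)$.

*Proof.* Put $h_{ij}=(U_j'-U_i')/\sigma_{ij}$. By (P1), $|\nabla h_{ij}|$ defines a continuous positive function on $\Gamma'_0$. After multiplying $U'$ by a smooth positive function of $x$, we may assume that this function is within $\varepsilon$ of $1$. With $\Phi_0=\mathrm{id}+W_0$, we then have
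$$h(\Phi_0,0)=0,\qquad |\nabla h(\Phi_0,0)-n|\le C\varepsilon\quad\text{on the sheets of }\Gamma^*.$$

**Finding the parametrization.** For a section $u$ with $\|u\|_1\le r$, put $\Phi=\mathrm{id}+W+Eu$ and
$$\mathcal Tu=u-h(\Phi,t)=n\cdot Eu-h(\Phi,t).$$
This is a section, because the cyclic sums $\sum\sigma_eh_e$ vanish identically.

We have $|\Phi-\Phi_0|\le C\sqrt t$. Hence $\nabla h$ is within $C\varepsilon+o(1)$ of $n$ at all the points involved, and $\|\nabla h(\Phi,t)-n\|_0\le C\varepsilon+o(1)$. The mean value theorem gives
$$|\mathcal Tu|\le(C\varepsilon+o(1))\sqrt t .$$
For $\xi$ tangent to the sheet,
$$\partial_\xi\mathcal Tu=\partial_\xi n\cdot Eu-(\nabla h(\Phi,t)-n)\cdot D\Phi\,\xi-n\cdot DW\xi .$$
Writing $[\cdot]$ for the increment between times $t'$ and $t$, with $3t/4\le t'\le t$, we also have
$$|[\mathcal Tu]|\le C|[W]|+(C\varepsilon+o(1))|[Eu]|+O\big(|t-t'|^{(1+\beta)/2}\big).$$

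These three estimates give $\|\mathcal Tu\|_1\le C\varepsilon+o(1)\le r$. Moreover,
$$|\mathcal Tu-\mathcal Tu'|\le(C\varepsilon+o(1))\,|E(u-u')| .$$
By Lemma 4.2(b), $\mathcal T$ is a contraction in the metric $\sup t^{-1/2}|u-u'|$. The ball $\|u\|_1\le r$ is complete in this metric. For small $T$ we obtain a fixed point with $\|u\|_1\le C\varepsilon$. It satisfies $h_{ij}(\Phi,t)=0$ on $\Gamma_{ij}^*$.

**The image is $\Gamma'_t$.** Put $\hat U=U'(\Phi,t)$. Near $\Gamma^*_{ij}$, the gradient of $\hat U_i-\hat U_j$ is within $C\varepsilon$ of the gradient of $y_j=U_i^*-U_j^*$.

In a reference chart, $\overline{\Omega_i^*}$ is an orthant and $\Gamma^*_{ij}$ is its face $y_j=0$. The function $\hat U_i-\hat U_j$ vanishes on this face and increases with $y_j$. So it is positive on $\overline{\Omega^*_i}\setminus\Gamma^*_{ij}$ in a fixed neighbourhood of the sheet. Outside that neighbourhood it is positive at $t=0$, and hence for small $t$.

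Thus $\hat U$ and $U^*$ have the same maximizing indices everywhere. This means $\Phi_t(\Gamma^*)=\Gamma_t'$.

**Second derivatives.** On an open sheet, Lemma 4.2(d) gives $\Phi=\mathrm{id}+W+\tilde X+vb$. The first three terms are smooth, the image is smooth, and $b$ is transverse to the image. By the implicit function theorem, $v$ is smooth.

The equation of motion becomes
$$(\omega\cdot b)(\partial_t-\kappa\operatorname{tr}_G\nabla^2)v=-\omega\cdot(\partial_t-\kappa\operatorname{tr}_G\nabla^2)(\mathrm{id}+W+\tilde X)+\text{lower-order terms in }v.$$
The coefficients are uniformly parabolic and bounded in $\|\cdot\|_0$. The right side has $\|\cdot\|_*$ norm at most $C\varepsilon+o(1)$. Also $\|v\|_1\le C\varepsilon$.

Interior Schauder estimates, applied as in Proposition 4.1, give $\|v\|_2\le C\varepsilon$ for small $T$. Hence $u=n\cdot\tilde X+v$ satisfies $\|u\|_2\le r$ and $\mathcal N(u)=0$. So $u$ is the zero found in Proposition 5.1. ∎

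**Proof of parts 1 and 3 of Theorem 1.1.** Consider two regular flows, and choose $\beta<\alpha_*$ below both of their Hölder exponents.

Suppose they agree at a time $s>0$. By Lemma 6.1 they agree shortly after $s$. By Lemma 2.1 the set of times at which they agree is closed. So they agree at all later times for which both are defined.

Now let $\Gamma_t'$ be any regular flow starting at $\Gamma_0=(\mathrm{id}+W_0)(\Gamma^*)$. By Lemma 2.1, $\Gamma'_s=(\mathrm{id}+W_0^s)(\Gamma^*)$ with $W_0^s\to W_0$ in $C^1$ as $s\to0$. Let $\Phi^s$ be the solution from Proposition 5.1 with datum $W_0^s$.

By Lemma 6.1 and the previous paragraph, $\Gamma'_{s+t}=\Phi^s_t(\Gamma^*)$ on a time interval independent of $s$. Letting $s\to0$ gives $\Gamma_t'=\Phi_t(\Gamma^*)$. This proves uniqueness.

Flows that agree on overlapping time intervals can be joined, by gluing their potentials with a cutoff in time and using (P2). So a maximal flow exists.

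Finally, suppose $\Gamma_{t_m}$ converges in $C^1$ to a regular cluster as $t_m\uparrow T_{\max}<\infty$. By part 2, the flows starting at $\Gamma_{t_m}$ exist for a uniform time. They extend the flow past $T_{\max}$, a contradiction. ∎

## 7. Regularity and the energy identity

Fix $\beta<\alpha_*$, a time $t_0\in(0,T_{\max})$ and a point $y\in\Gamma_{t_0}$. Write $\Gamma_{t_0}=(\mathrm{id}+W_0)(\Gamma^*)$, and let $p_0\in\Gamma^*$ correspond to $y$. Choose $E$ as in Lemma 4.2(e) at $p_0$.

For small $s>0$, Lemma 2.1 gives $\Gamma_{t_0-s}=(\mathrm{id}+W^s_0)(\Gamma^*)$ with $W_0^s$ close to $W_0$. Let $\Phi^{\tau,a}$ be the solution from Proposition 5.1 with this datum. The clusters $\Phi_t^{\tau,a}(\Gamma^*)-ta$ form a regular flow with speeds $\tau\kappa$. By uniqueness,
$$\Phi^{\tau,a}_t(\Gamma^*)-ta=\Gamma_{t_0-s+\tau t}.\tag{7.1}$$
Taking $(\tau,a)=(1,0)$ shows that the flow has $C^{1+\beta}$ potentials near $t_0$.

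**The strata are analytic.** Let $p=(\Phi_s^{1,0})^{-1}(y)$. It lies in the stratum of $p_0$ and is close to $p_0$ when $s$ is small. For small $a\in Q^\perp$ and $\tau$ near $1$, consider
$$(\tau,a)\longmapsto\big(\Phi_s^{\tau,a}(p)-sa,\ t_0+(\tau-1)s\big).$$
This map is analytic. By (7.1), it takes values in the space-time track of the stratum through $(y,t_0)$.

The only part of $\Phi_s^{\tau,a}(p)$ that depends on the parameters is $Eu(p,s)$, which lies in $Q$. So the image of the map is an analytic graph over an open subset of $Q^\perp\times\mathbb R$. The track is a topological manifold of the same dimension. By invariance of domain, it coincides with this graph near $(y,t_0)$.

**Smoothness up to triple junctions.** Near a point where exactly three phases meet, each sheet is the graph of a $C^{1+\beta}$ function solving the graphical mean curvature equation. By the previous step, its lateral boundary and its boundary values are analytic. Schauder theory for the Dirichlet problem gives $C^{2+\beta}$ regularity up to the boundary. Iterating gives smoothness.

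**The velocity field.** The map $\tau\mapsto\Phi_s^{\tau,0}$ is analytic with values in $C^{1,\beta}(M)$, and it parametrizes $\Gamma_{t_0+(\tau-1)s}$. Therefore
$$V=s^{-1}\big(\partial_\tau\Phi_s^{\tau,0}\big|_{\tau=1}\big)\circ(\Phi_s^{1,0})^{-1}\in C^{1,\beta}(M)$$
is a velocity field for the flow at time $t_0$. Its normal part on each sheet is $\kappa_{ij}\vec H$. In particular, $\vec H$ is bounded up to all junctions. This proves part 4.

**The energy identity.** Differentiating the area formula for the same parametrization gives
$$\frac d{dt}\int_{\Gamma_t}\varphi=\int\big(\nabla\varphi\cdot V+\varphi\operatorname{div}_\Gamma V\big)=\int\big(\nabla\varphi\cdot V^\perp+\operatorname{div}_\Gamma(\varphi V)\big),$$
where the integrals carry the weights $\sigma_{ij}$.

Each sheet is a $C^1$ manifold with corners, smooth in its interior, with bounded mean curvature. Exhausting it from the inside shows that the divergence theorem applies. The boundary terms cancel, because Herring's condition gives $\sum\sigma_e\eta_e=0$. Hence
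$$\int\operatorname{div}_\Gamma(\varphi V)=-\int\varphi\,\vec H\cdot V.$$
Substituting $V^\perp=\kappa\vec H$ proves part 5 and completes the proof of Theorem 1.1. ∎
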